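\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Uniqueness and nondegeneracy of positive solutions to fractional Dirichlet problems in convex domains with large inradius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the subcritical equation $(-\Delta)^su+\lambda u=u^p$ with zero exterior data has exactly one positive solution, which is nondegenerate, in every bounded convex domain of inradius at least $R_*\lambda^{-1/(2s)}$. The constant $R_*$ depends only on the dimension, $s$ and $p$. We assume no symmetry, no smoothness, and no bound on the diameter of the domain or on the energy or Morse index of the solutions. The main tools are a concavity theorem for the interaction of a peak with the boundary and a virial inequality related to continuous Steiner symmetrization. Nonconvex symmetric domains are also treated.
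\end{abstract}

\noindent\textsc{Keywords:} Fractional Laplacian, uniqueness, nondegeneracy, convex domains.
\medskip

\noindent\textsc{MSC2020:} 35R11, 35A02, 35B25.

\section{Introduction and main results}

The number of positive solutions of the subcritical problem
\begin{equation}\label{local}
-\Delta u+\lambda u=u^p\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
depends on the shape of the bounded domain $\Omega\subset\R^N$. There is only one in a ball \cite{GNN,Kw}, and there may be several in a dumb-bell \cite{D88}. A conjecture going back to \cite{Ka,D88} asserts that convexity implies uniqueness. For $N=2$ and $\lambda=0$, this was proved for least-energy solutions in \cite{Lin}, and for all positive solutions in the recent preprints \cite{CLPZZ,BCDT}. For $\lambda>0$, Dancer \cite{D95} proved uniqueness in large symmetric domains.

This paper concerns the nonlocal problem
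\begin{equation}\label{P}
(-\Delta)^su+\lambda u=u^p,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^N\setminus\Omega,
\end{equation}
where $u\in H^s(\R^N)$ and, throughout,
\[
N\geq2,\qquad s\in(0,1),\qquad 1<p<\frac{N+2s}{N-2s},\qquad\lambda>0.
\]
A least-energy solution always exists. A solution $u$ is \emph{nondegenerate} if $v=0$ is the only solution in $H^s(\R^N)$ of
\begin{equation}\label{L}
(-\Delta)^sv+\lambda v=pu^{p-1}v\quad\text{in }\Omega,\qquad v=0\quad\text{in }\R^N\setminus\Omega.
\end{equation}

Dieb, Ianni and Salda\~na \cite{DIS} proved that the \emph{least-energy} solution of \eqref{P} is unique and nondegenerate in large balls. They also treated $\Omega=RD$ with $R\ge R_0(D,p,\lambda,s)$, where $D$ is convex in the coordinate directions and invariant under a group $O(m_1)\times\dots\times O(m_\ell)$ with all $m_i\geq2$. Fall and Weth \cite{FW2} then obtained uniqueness and nondegeneracy of solutions of Morse index one in every ball; see also \cite{DP}. Results on all positive solutions are available for $s$ or $p$ close to $1$ \cite{DIS22}, in some one-dimensional cases \cite{FW1}, and for slightly subcritical problems in symmetric domains \cite{DMIS}. In large dilations of a smooth domain, solutions with one peak were constructed in \cite{DDDV}.

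Let $r(\Omega)$ be the inradius of $\Omega$, that is, the radius of a largest ball contained in it. The main result reads as follows.

\begin{theorem}\label{main}
There is $R_*=R_*(N,s,p)$ with the following property. If $\Omega\subset\R^N$ is a bounded convex domain and $\lambda^{\frac1{2s}}r(\Omega)\geq R_*$, then \eqref{P} has exactly one solution, and this solution is nondegenerate.
\end{theorem}

Compared with \cite[Theorem 1.1]{DIS}, the ball is replaced by an arbitrary convex domain, all positive solutions are covered, and the threshold is the same for all domains. In particular, $\Omega$ may have corners and thin tips, and its diameter may be arbitrarily large compared with its inradius. We do not know whether the condition on the inradius can be dropped; that would be the fractional version of the conjecture above.

The proof has two main ingredients. The first locates a single peak. Without symmetry, the position of a peak is decided by its interaction with the boundary, and in an elongated domain this interaction varies too slowly to be read from an asymptotic expansion. We prove instead an exact concavity property (Theorem~\ref{concave}). It comes from a supermodularity inequality and a scaling inequality, much as in Choquet's theorem that submodular homogeneous functionals are convex \cite{Ch}.

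The second ingredient excludes all other configurations. Since the energy is not bounded, a solution could have many peaks or be large on extended sets. We split the Pohozaev identity into the contribution of the isolated peaks, which is controlled by concavity, and a remainder. The remainder is controlled by a virial inequality (Lemma~\ref{virial}), which is an infinitesimal form of Brock's continuous Steiner symmetrization \cite{Br}. This symmetrization was applied to nonlocal equilibria in \cite{CHVY}.

We also need to know that the ground state of Frank, Lenzmann and Silvestre \cite{FLS} is the only positive decaying solution in $\R^N$. For $N=1$ and certain ranges of $s$ and $p$, this is shown in \cite{FW1,JZZ}. We include a proof for $N\ge2$ (Proposition~\ref{entire}). It also leads to the following extension of \cite[Theorem 1.4]{DIS} to all positive solutions and to domains with no rotational symmetry.

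\begin{theorem}\label{sym}
Theorem~\ref{main} also holds for bounded Lipschitz domains which, for each $i=1,\dots,N$, are symmetric with respect to $\{x_i=0\}$ and convex in the $x_i$-direction.
\end{theorem}

Rescaling gives a statement on singular perturbations.

\begin{corollary}
Let $D$ be a bounded convex domain, or a domain as in Theorem~\ref{sym}. If $0<\eps\leq\lambda^{\frac1{2s}}r(D)/R_*$, then
\[
\eps^{2s}(-\Delta)^su+\lambda u=u^p\quad\text{in }D,\qquad u=0\quad\text{in }\R^N\setminus D
\]
has exactly one positive solution, and this solution is nondegenerate.
\end{corollary}

Section~\ref{sec:pre} contains a priori estimates and the analysis in $\R^N$. The concavity result is proved in Section~\ref{sec:conc}, and Theorems~\ref{main} and~\ref{sym} in Section~\ref{sec:large}.

\section{Notation and preliminary results}\label{sec:pre}

By scaling we take $\lambda=1$. Constants $c,C>0$ depend only on $N,s,p$ unless otherwise indicated. We write $|\cdot|_q$ for the $L^q$ norm, $\la f,h\ra=\int fh$, and
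\[
A:=(-\Delta)^s+1,\qquad\alpha:=N+2s,\qquad W(x):=(1+|x|)^{-\alpha},\qquad\delta(x):=\operatorname{dist}(x,\R^N\setminus\Omega),
\]
\[
\cE(w,v):=\frac{c_{N,s}}2\iint\frac{(w(x)-w(z))(v(x)-v(z))}{|x-z|^\alpha}\,dx\,dz,\qquad\|w\|^2:=\cE(w,w)+|w|_2^2 ,
\]
where $c_{N,s}$ is the normalizing constant of $(-\Delta)^s$.

For measurable $K$, let $\cH^s_0(K)$ consist of the functions in $H^s(\R^N)$ that vanish a.e.\ outside $K$, and let $G_K$ be the solution operator of $A$ in this space. It preserves positivity and increases with $K$. The operator $G_{\R^N}$ is the convolution with a radial, strictly decreasing kernel $G$, which satisfies
\[
\textstyle\int G=1,\qquad G\geq cW,\qquad G+|x||\nabla G|\leq C\min\{|x|^{2s-N},|x|^{-\alpha}\};
\]
see \cite[Appendix C]{FLS}, and note that $-G'(r)/(2\pi r)$ is the corresponding kernel in dimension $N+2$. The kernel $\widetilde G$ of $(A-\frac12)^{-1}$ obeys the same upper bound, so $\widetilde G*W\leq CW$. By iteration, for bounded $z,h\geq0$,
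\begin{equation}\label{comp}
z\leq G*(h+z/2)\quad\Longrightarrow\quad z\leq\widetilde G*h .
\end{equation}

We use the following standard facts \cite{FR,JW,TX}: interior H\"older and Schauder estimates, in which the exterior values of a function $h$ enter only through $\int|h|W$; Harnack's inequality for $(-\Delta)^sh=qh$ with $q$ bounded and $h\ge0$ in $\R^N$; Hopf's lemma in balls; and the strong maximum principle, also for antisymmetric functions. In a bounded Lipschitz domain, solutions of \eqref{P} and \eqref{L} are bounded, continuous in $\R^N$ and smooth in $\Omega$.

Fix $0\le\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$ and $\zeta>0$ on $\overline{B_{1/2}}$, and put $[h]:=\la\zeta,h\ra$. A nonzero function $0\le\varphi\in C_c^\infty(B_{1/4})$ satisfies $A\varphi\leq C\zeta-cW$. Testing with it gives
\begin{equation}\label{tail}
\la W,h\ra\leq C_0[h]\qquad\text{if $h\geq0$ is bounded and $Ah\geq0$ in $B_1$.}
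\end{equation}

\subsection{A priori bounds and the linearized problem}

We recall that $(-\Delta)^sv=v^p$ has no bounded positive solution in $\R^N$ \cite{CLL}.

\begin{lemma}\label{universal}
Every solution of \eqref{P} in a bounded Lipschitz domain satisfies $u^{p-1}\leq C(1+\delta^{-2s})$ in $\Omega$. Moreover, $u$ and its first two derivatives are bounded by $C$ on $\{\delta\geq2\}$.
\end{lemma}

\begin{proof}
If the first bound fails, the doubling lemma \cite[Lemma 5.1]{PQS} and a rescaling give $v_n\geq0$ with $v_n(0)=1$, and with $v_n\leq C$ and $(-\Delta)^sv_n+o(1)v_n=v_n^p$ in $B_n$. By \eqref{tail} and interior estimates, a subsequence converges locally to a bounded $v\geq0$ with $v(0)=1$. As in \cite{DJXY}, the limit solves $(-\Delta)^sv=v^p+b$, where
\[
b=\lim_{R\to\infty}\lim_{n\to\infty}c_{N,s}\int_{|z|>R}v_n(z)|z|^{-\alpha}\,dz\geq0 .
\]
Comparison with the torsion function of $B_R$ gives $v(0)\geq cbR^{2s}$ for all $R$. So $b=0$, contrary to \cite{CLL}. The second assertion follows from \eqref{tail} and interior estimates.
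\end{proof}

For a solution $u$, write $\mathcal B_u(\varphi):=\|\varphi\|^2-p\int u^{p-1}\varphi^2$.

\begin{lemma}\label{stable}
Let $U$ be a bounded positive solution of $AU=U^p$ in $\R^N$. Then $\mathcal B_U$ takes negative values. If $U$ is monotone in a direction $e$, then $\partial_eU\equiv0$.
\end{lemma}

\begin{proof}
Suppose $\mathcal B_U\geq0$. As in \cite{DDW}, test with $U\chi$, where $\chi^2=W(\cdot/R)$. We have
\[
\int\frac{(\chi(x)-\chi(z))^2}{|x-z|^{\alpha}}\,dz\leq CR^{-2s}\chi(x)^2,\qquad\text{hence}\qquad(p-1)\int U^{p+1}\chi^2\leq CR^{-2s}\int U^2\chi^2 .
\]
By H\"older's inequality, $\int U^{p+1}\chi^2\leq CR^{N-2s\frac{p+1}{p-1}}\to0$ as $R\to\infty$, which is absurd. If $\partial_eU\geq0$ and $\partial_eU\not\equiv0$, then $\partial_eU$ is a positive solution of the linearized equation, and this implies $\mathcal B_U\geq0$.
\end{proof}

\begin{lemma}\label{odd}
Let $\Omega$ be $\R^N$ or a domain as in Theorem~\ref{sym}. Let $u$ be a solution of \eqref{P} which is even in $x_1$ and strictly decreasing in $|x_1|$ in $\Omega$. If $\varphi\in\cH^s_0(\Omega)$ is odd in $x_1$, then $\mathcal B_u(\varphi)\geq0$, with equality only if $\varphi$ is a multiple of $\partial_1u$ in $\Omega$.
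\end{lemma}

\begin{proof}
First let $\varphi\in C_c^\infty(\Omega\setminus\{x_1=0\})$. The function $\psi(x)=(u(x-\tau e_1)-u(x+\tau e_1))/(2\tau)$ is odd, and nonnegative for $x_1>0$. For small $\tau>0$, it has no zeros on $\operatorname{supp}\varphi$ and solves $A\psi=c_\tau\psi$ there, with $c_\tau\to pu^{p-1}$ uniformly as $\tau\to0$. If $\bar z$ denotes the reflection of $z$, Picone's identity gives
\[
\|\varphi\|^2-\int c_\tau\varphi^2\geq c_{N,s}\iint_{\{\psi>0\}^2}\Big(\frac1{|x-z|^\alpha}-\frac1{|x-\bar z|^\alpha}\Big)\frac{(\varphi(x)\psi(z)-\varphi(z)\psi(x))^2}{\psi(x)\psi(z)}\,dx\,dz .
\]
The kernel is positive, and $\psi\to-\partial_1u$ locally uniformly in $\Omega$. Both claims follow by density and Fatou's lemma.
\end{proof}

\subsection{Positive solutions in $\R^N$}

We quote Proposition 3.1 and Theorems 1, 3 and 4 of \cite{FLS}, numbered as in the arXiv version.

\begin{proposition}\label{FLS}
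\begin{itemize}
\item[(i)] Every positive solution $u\in H^s(\R^N)$ of $Au=u^p$ is smooth and, after a translation, radial, strictly decreasing and comparable to $W$.
\item[(ii)] Exactly one positive radial solution $Q$ has Morse index one. The kernel of $A-pQ^{p-1}$ in $L^2(\R^N)$ is spanned by $\partial_1Q,\dots,\partial_NQ$.
\item[(iii)] Let $V$ be radial, nonincreasing, bounded and Lipschitz. If $\varphi$ is a bounded radial solution of $A\varphi=V\varphi$ that tends to $0$ at infinity, and $\varphi(0)=0$, then $\varphi\equiv0$.
\end{itemize}
\end{proposition}

The next proof follows the pattern of Rabinowitz's global bifurcation argument \cite{Ra}, with the rank of an eigenvalue in place of the number of zeros. Looking at solutions of extremal height is familiar from the shooting method \cite{Kw}.

\begin{proposition}\label{entire}
Every positive solution of $Au=u^p$ in $\R^N$ that tends to $0$ at infinity is a translate of $Q$.
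\end{proposition}

\begin{proof}
By \eqref{comp}, such a solution is $O(W)$, so it lies in $H^s$ and may be assumed radial and decreasing. Let $\cS$ be the set of these radial solutions. Fix $\vartheta$ with $\max\{\frac12,\frac1p\}<\vartheta<1$, and let $X$ be the space of continuous radial functions with norm $\sup|\varphi|W^{-\vartheta}$. Fix $u\in\cS$ and consider
\begin{equation}\label{forced}
y=G*\big(y_+^p+(t-t^p)u^p\big),\qquad(t,y)\in[0,1]\times X.
\end{equation}

\emph{Step 1. The solutions of \eqref{forced} are radially nonincreasing and form a compact set.}

Let $y\neq0$, so that $y>0$. For $\ell>0$, let $y^\ell$ be its reflection in $\{x_1=\ell\}$ and $z_\ell=(y-y^\ell)_+\one_{\{x_1>\ell\}}$. Since $u$ and $G$ are decreasing, $z_\ell\leq G*(py^{p-1}z_\ell)$. The operator on the right is compact in $L^2$. Hence $z_\ell=0$ eventually along any sequence of $\ell$'s for which $\one_{\{z_\ell>0\}}\to0$ a.e. This applies as $\ell\to\infty$. It also applies as $\ell\to\ell_0>0$ if $z_{\ell_0}=0$, since then $y<y^{\ell_0}$ in $\{x_1>\ell_0\}$ by the strong maximum principle. Thus $z_\ell=0$ for all $\ell>0$, and $y$ is nonincreasing.

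A blow-up at the origin and \cite{CLL} give a uniform bound for $y$. The decay is also uniform. Otherwise $y_n(r_ne_1)=\theta\in(0,1)$ with $r_n\to\infty$, and a subsequence of $y_n(\cdot+r_ne_1)$ converges to a monotone solution $U(x_1)$ of $AU=U^p$ with $U(0)=\theta$. By Lemma~\ref{stable} it is constant, which is impossible. Now \eqref{comp} and interior estimates give $y+|\nabla y|\leq C_uW$, and compactness follows. Taking $t=0$, and noting that elements of $\cS$ have maximum at least $1$, we see that $\cS$ is compact.

\emph{Step 2. If $u$ has radial Morse index at least two, there are $y_\pm\in\cS$ with $y_-(0)<u(0)<y_+(0)$.}

For $(\tau,t,\varphi)\in\R\times[0,1]\times X$, consider the system
\begin{equation}\label{system}
\varphi(0)=1,\qquad\varphi=G*(V\varphi),\qquad\text{where }V:=p\int_0^1(tu+\sigma\tau\varphi)_+^{p-1}\,d\sigma .
\end{equation}
This is a fixed point equation for the compact map $(t,\varphi)\mapsto(t+1-\varphi(0),G*(V\varphi))$, with parameter $\tau$. For any solution, $y=tu+\tau\varphi$ solves \eqref{forced}. By Step 1, $V=p\int_0^1((1-\sigma)tu+\sigma y)^{p-1}d\sigma$ is nonincreasing and $0<V\leq C_uW^{p-1}$. It is Lipschitz because $|\nabla u|/u$ and, if $y\ne0$, $|\nabla y|/y$ are bounded. By Proposition~\ref{FLS}(iii), the compact symmetric operator $\psi\mapsto G*(V\psi)$ on $H^s_{\rm rad}(\R^N)$ has simple eigenvalues $\nu_1>\nu_2>\dots$. They depend continuously on $V\in L^\infty$, and one of them equals $1$. Therefore the set $\Sigma$ of solutions of \eqref{system} with $\nu_2=1$ is open and closed in the set of all solutions.

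The set $\Sigma$ is compact. Indeed, by Step 1 any sequence in $\Sigma$ has a subsequence along which $t$, $y$, $\tau=y(0)-tu(0)$ and $V$ converge. Along a further subsequence, $\varphi/\|\varphi\|_X$ converges in $X$ to an eigenfunction, which does not vanish at $0$. So $\varphi$ converges as well. On $\Sigma$ the function $\varphi$ changes sign, so $t\neq0$ and $y\neq0$ there.

For $\tau=0$ we have $V=t^{p-1}pu^{p-1}$. By the assumption on $u$, the set $\Sigma\cap\{\tau=0\}$ is a single point $(t_*,\varphi_*)$, and $0<t_*<1$. The linearization of \eqref{system} in $(t,\varphi)$ at this point is
\[
\dot\varphi(0)=0,\qquad\dot\varphi-G*(V\dot\varphi)=(p-1)\dot t\,\varphi_*/t_* .
\]
Testing with $V\varphi_*$ gives $\dot t=0$, and then $\dot\varphi=0$. So this point has Leray--Schauder index $\pm1$. Since $\Sigma$ has no points with $|\tau|$ large, homotopy invariance of the degree shows that neither $\Sigma\cap\{\tau\geq0\}$ nor $\Sigma\cap\{\tau\leq0\}$ is contained in $\{0<t<1\}$. Both therefore meet $\{t=1\}$, which gives $y_\pm$.

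\emph{Step 3. Conclusion.}

By Step 2, any maximizer or minimizer of $u\mapsto u(0)$ on $\cS$ has radial Morse index one. A nonradial eigenfunction has a nonzero odd part with respect to some hyperplane through $0$, so its eigenvalue is nonnegative by Lemma~\ref{odd}. Thus every such extremizer has Morse index one and equals $Q$. It follows that $u(0)$ is constant on $\cS$. Hence all elements of $\cS$ are extremizers, and $\cS=\{Q\}$.
\end{proof}

\section{A concavity result for the truncated problem}\label{sec:conc}

\subsection{The truncated problem}

Let $\kappa\in(0,\frac12)$, to be fixed in Lemma~\ref{choice}, and define $t_0$ by $pt_0^{p-1}=\kappa$. We split
\[
t_+^p=g(t)+k(t),\qquad g(t):=\int_0^t\min\{p\sigma_+^{p-1},\kappa\}\,d\sigma .
\]
Both functions are $C^1$, convex and nonnegative, and $k(t)>0$ exactly when $t>t_0$. Let $\hat g,\hat k$ be their primitives vanishing at $0$. For measurable $K$ and $0\leq f\in C_c^1(\R^N)$, set
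\[
T(K,f):=\max_{w\in\cH_0^s(K)}J_f(w),\qquad J_f(w):=\la f,w\ra-\frac12\|w\|^2+\int\hat g(w).
\]
The functional $J_f$ is uniformly concave. Its maximizer $w_{K,f}\geq0$ is the fixed point of the order-preserving contraction $w\mapsto G_K(f+g(w))$, and it is the gradient of $T(K,\cdot)$ at $f$. Any solution $u$ of \eqref{P} satisfies $u=w_{\Omega,k(u)}$. We also set
\[
Zf:=x\cdot\nabla f+\frac\alpha2f,\qquad\Psi(t):=st^2+\frac{N-2s}2\,tg(t)-N\hat g(t),
\]
\[
P(K,f):=\la Zf,w_{K,f}\ra-\int\Psi(w_{K,f}).
\]
Since $\Psi'=2s(t-g)+\frac{N-2s}2(tg'-g)$, the function $\Psi$ is increasing and convex on $[0,\infty)$. In particular it is superadditive there, as is $g$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] $w_{K,f}$ increases with $K$, and $w_{K,f}+w_{K,f'}\leq w_{K,f+f'}\leq w_{K,f}+\widetilde G*f'$.
\item[(ii)] $T(K_1,f)+T(K_2,f)\leq T(K_1\cup K_2,f)+T(K_1\cap K_2,f)$.
\item[(iii)] $R\frac d{dR}T(RK,f)=P(RK,f)$.
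\item[(iv)] If $K$ is convex and contains $0$, then $P(K,f+f')\geq P(K,f)+P(K,f')$ and $P(K,f)\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the fixed point equation and \eqref{comp}. Part (ii) follows from
\[
J_f(w_1)+J_f(w_2)\leq J_f(\max\{w_1,w_2\})+J_f(\min\{w_1,w_2\}).
\]
For (iii), write
\[
T(RK,f)=\max_{w\in\cH^s_0(K)}\Big\{R^N\la f(R\,\cdot),w\ra-\frac{R^{N-2s}}2\cE(w,w)-R^N\int\Big(\frac{w^2}2-\hat g(w)\Big)\Big\}.
\]
The maximizer is unique and continuous in $R$, so we may differentiate with $w$ fixed. At $R=1$, the identity $\|w\|^2=\la f+g(w),w\ra$ turns the result into $P(K,f)$.

For (iv), let $K\subset K'$ and $w=w_{K,f}$. The function $h_f=w_{K',f}-w$ is the fixed point of the contraction
\[
h\mapsto(G_{K'}-G_K)(f+g(w))+G_{K'}\big(g(w+h)-g(w)\big).
\]
For $h\ge0$ this expression increases with $f$, $w$ and $h$. So $h_f$ increases with $f$. As $h_f$ is the gradient of $T(K',\cdot)-T(K,\cdot)$, this nonnegative functional is superadditive. Take $K'=RK$ and let $R\downarrow1$.
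\end{proof}

The sources $f$ of interest are close to $k(Q)$. Given $L,\eta>0$, let
\[
\cF:=\{f\in C_c^1(B_L):\ f\geq0,\ \|f-k(Q)\|_{C^1}\leq\eta\}.
\]

\begin{lemma}\label{choice}
There are $\kappa$, $L\ge2$, $\eta$, $d_0\geq L+2$ and $c_0>0$ such that $Q<t_0$ outside $B_{L-1}$ and the following holds for all $f\in\cF$.
\begin{itemize}
\item[(a)] If $h\geq0$ is bounded and $0\leq Ah\leq\kappa h$ in $B_{d_0}$, then $\la Zf,h\ra\leq-c_0[h]$ and $\sup_{B_L}h\leq C[h]$.
\item[(b)] If $B_{d_0}\subset K\subset K'$, then $h=w_{K',f}-w_{K,f}$ is as in (a), and $c[h]\leq T(K',f)-T(K,f)\leq C[h]$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose $\kappa$ small, then $L$, and then $\eta$ small and $d_0$ large.

(a) Put $4c_0:=-\int Z(Q^p)=\frac{N-2s}2\int Q^p$. Fix a cut-off function $\chi$ equal to $1$ on a ball so large that $\psi:=\chi Z(Q^p)$ satisfies $\int\psi\leq-3c_0$, and $\frac\alpha2(1-\chi)Q^p\leq\frac{c_0}{2C_0}W$. Since $x\cdot\nabla k(Q)\leq0$, for $\kappa$ and $\eta$ small we have $Zf\leq\psi+\frac{c_0}{C_0}W$. By \eqref{tail},
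\[
\la Zf,h\ra\leq\la\psi_0,h\ra-2c_0[h],\qquad\text{where }\psi_0:=\psi-\Big(\int\psi\Big)\zeta .
\]
As $\int\psi_0=0$, the function $\varphi=G*\psi_0$ and its derivatives are $O(|x|^{-\alpha-1})$. Let $\chi_0$ be a standard cut-off function between $B_{d_0/2}$ and $B_{d_0}$. Then $|A((1-\chi_0)\varphi)|\leq Cd_0^{-1}W$, and so
\[
\la\psi_0,h\ra=\la\chi_0\varphi,Ah\ra+\la A((1-\chi_0)\varphi),h\ra\leq C(\kappa+d_0^{-1})\la W,h\ra\leq c_0[h].
\]
Here $C$ is independent of $\kappa$ and $d_0$. Finally, $(-\Delta)^sh\leq0$ in $B_{d_0}$, so the mean value inequality and \eqref{tail} give $\sup_{B_L}h\leq C\la W,h\ra\le C[h]$.

(b) Write $w=w_{K,f}$ and $w'=w_{K',f}$. In $B_{d_0}$ we have $Ah=g(w')-g(w)\in[0,\kappa h]$. Let $\Theta(t)=\frac12tg(t)-\hat g(t)$, so that $0\leq\Theta'(t)\leq\kappa t$. Then
\[
T(K',f)-T(K,f)=\frac12\la f,h\ra-\int\big(\Theta(w')-\Theta(w)\big).
\]
For $\kappa$ and $\eta$ small, $c\zeta\leq f\leq CW$ and $w'\leq\widetilde G*f\leq CW$, with constants independent of $\kappa$. So the first term is comparable to $[h]$, and the integral lies between $0$ and $C\kappa[h]$.
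\end{proof}

\subsection{Concavity with respect to translations}

\begin{theorem}\label{concave}
For every $\Lambda>0$ there is $d>d_0$ with the following property. Let $\Omega$ be a bounded convex domain, $f\in\cF$, $\delta(x_1),\delta(x_2)\geq d$ and $K_i=\Omega-x_i$. Then
\[
2T\Big(\Omega-\frac{x_1+x_2}2,f\Big)-T(K_1,f)-T(K_2,f)\geq\Lambda\mu(f)^2,
\]
where $\mu(f):=T(K_1\cup K_2,f)-T(K_1\cap K_2,f)$.
\end{theorem}

\begin{proof}
We omit $f$ from the notation.

\emph{Step 1. Two scaling inequalities.}

Let $B_{d_0}\subset K\subset K'$. Since $\Psi$ is increasing, Lemma~\ref{choice} gives $P(K')-P(K)\leq-\gamma(T(K')-T(K))$ with a fixed $\gamma>0$. By Lemma~\ref{basic}(iii),
\begin{equation}\label{scal}
T(RK')-T(RK)\leq R^{-\gamma}\big(T(K')-T(K)\big)\qquad\text{for }R\geq1 .
\end{equation}
We also see that $P$ decreases as the set increases. Hence $P(B_d)\log(d/d_0)\leq T(B_d)-T(B_{d_0})\leq C$, and
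\begin{equation}\label{omega}
T(RK)-T(K)\leq\omega\log R\qquad\text{for }K\supset B_d,\ R\geq1,\qquad\text{with }\omega:=\frac C{\log(d/d_0)} .
\end{equation}

\emph{Step 2. Reduction to nested sets.}

For a bounded measurable function $\beta$ on the unit sphere, write $T(\beta)$ for the value of $T$ on $\{x:|x|<e^{\beta(x/|x|)}\}$. Let $\beta_i$ correspond to $K_i$, and put $\beta=\min\{\beta_1,\beta_2\}$ and $\theta=\frac12|\beta_1-\beta_2|$. Then $\mu=T(\beta+2\theta)-T(\beta)$. By convexity, the radial function of $\Omega-\frac{x_1+x_2}2$ is at least $\frac12(e^{\beta_1}+e^{\beta_2})\geq e^{\beta+\theta}$. In view of Lemma~\ref{basic}(ii), it suffices to prove that
\begin{equation}\label{nested}
2M-\mu\geq\frac{\gamma}{8\omega}\mu^2,\qquad\text{where }M:=T(\beta+\theta)-T(\beta).
\end{equation}

\emph{Step 3. Proof of \eqref{nested}.}

For $\eps>0$ and $j\geq1$, let $E_j=\{\theta\geq j\eps\}$ and $\theta_j=\eps\sum_{i\leq j}\one_{E_i}$, with $\theta_0=0$. Put $\Delta_j(b)=T(b+\eps\one_{E_j})-T(b)$ and $m_j=\Delta_j(\beta+\theta_{j-1})\geq0$. By monotonicity and \eqref{omega},
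\[
\sum_jm_j\leq M\qquad\text{and}\qquad\sum_{j\leq i}m_j\leq\omega i\eps .
\]
If $b\leq b'$ with equality on $E_j$, then Lemma~\ref{basic}(ii), applied to $b+\eps\one_{E_j}$ and $b'$, gives $\Delta_j(b)\leq\Delta_j(b')$. Now $\theta_{j-1}\leq(j-1)\eps$, with equality on $E_j$. Using also \eqref{scal}, we find
\begin{align*}
T(\beta+2\theta_j)-T(\beta+2\theta_{j-1})&=\Delta_j(\beta+2\theta_{j-1})+\Delta_j(\beta+2\theta_{j-1}+\eps\one_{E_j})\\
&\leq\Delta_j(\beta+\theta_{j-1}+(j-1)\eps)+\Delta_j(\beta+\theta_{j-1}+j\eps)\\
&\leq2e^{-\gamma(j-1)\eps}m_j .
\end{align*}
For large $j$ we have $\theta_j\geq\theta-\eps$, so the left-hand sides add up to at least $\mu-2\omega\eps$. Given $\tau\geq0$, split the sum at $(j-1)\eps=\tau$ and let $\eps\to0$. This yields
\[
\mu\leq2e^{-\gamma\tau}M+2(1-e^{-\gamma\tau})\omega\tau,\qquad\text{that is,}\qquad2M-\mu\geq(e^{\gamma\tau}-1)(\mu-2\omega\tau).
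\]
The choice $\tau=\mu/(4\omega)$ gives \eqref{nested}.
\end{proof}

\subsection{Monotonicity of the force}

We call $f\in\cF$ \emph{centered} if $\int zf(z)\,dz=0$. The \emph{force} and the \emph{defect} of a pair $(x,f)\in\Omega\times\cF$ are
\[
F(x,f):=\nabla_xT(\Omega-x,f)=-\la\nabla f,w_{\Omega-x,f}\ra,\qquad\eps(x,f):=\sup_{B_L}|f-k(w_{\Omega-x,f})| .
\]
Both vanish if $f=k(u)(x+\cdot)$ for a solution $u$ of \eqref{P}.

\begin{proposition}\label{mono}
After decreasing $\eta$, there is $d_1\ge d_0$ such that the following holds in every bounded convex domain $\Omega$. For $i=1,2$, let $\delta(x_i)\geq d_1$, let $f_i\in\cF$ be centered, and set $w_i=w_{\Omega-x_i,f_i}$, $F_i=F(x_i,f_i)$ and $\eps_i=\eps(x_i,f_i)$. Then
\[
(F_1-F_2)\cdot(x_2-x_1)\geq c\,\la W,|w_1-w_2|\ra^2-C(\eps_1+\eps_2)^2 .
\]
\end{proposition}

\begin{proof}
We first claim that, if $\eta$ is small, $d_1$ is large and $K\supset B_{d_1}$, then
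\begin{equation}\label{coer}
|f_1-f_2|_\infty\leq C\sup_{B_L}\big|f_1-f_2-k(w_{K,f_1})+k(w_{K,f_2})\big| .
\end{equation}
Otherwise there are sequences with $\eta\to0$ and $d_1\to\infty$ for which the supremum is $o(|f_1-f_2|_\infty)$. Along them $w_{K,f_i}\to w_{\R^N,k(Q)}=Q$ locally uniformly. The functions $(w_{K,f_1}-w_{K,f_2})/|f_1-f_2|_\infty$ are bounded by $CW$, and a subsequence converges locally uniformly to some $v$. Consequently $(f_1-f_2)/|f_1-f_2|_\infty\to k'(Q)v$ uniformly. So $v\neq0$ and $Av=pQ^{p-1}v$, that is, $v=\xi\cdot\nabla Q$ with $\xi\neq0$. But centering gives $0=\int z\,k'(Q)v\,dz=-\xi\int k(Q)$. This contradiction proves \eqref{coer}.

Now use the notation of Theorem~\ref{concave}, and let $h_f=w_{K_1\cup K_2,f}-w_{K_1\cap K_2,f}$. This is the gradient of $\mu(f)$, and it dominates $|w_{K_1,f}-w_{K_2,f}|$. By \eqref{tail} and Lemma~\ref{choice},
\[
\la W,h_f\ra+\sup_{B_L}h_f\leq C\mu(f)\qquad\text{for }f\in\cF.
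\]
Gronwall's lemma on segments of the convex set $\cF$ then shows that all the numbers $\mu(f)$ are comparable to $\mu:=\mu(f_1)$. From \eqref{coer} with $K=K_1$ we deduce
\begin{equation}\label{diff}
|f_1-f_2|_\infty+\la W,|w_1-w_2|\ra\leq C(\mu+\eps_1+\eps_2).
\end{equation}
Let $H(f)=T(K_2,f)-T(K_1,f)$. Its gradient is bounded by $h_f$, so $|H(f_1)-H(f_2)|\leq C\mu|f_1-f_2|_\infty$. By Theorem~\ref{concave}, for any given $\Lambda$ and for $d_1$ large, $x\mapsto T(\Omega-x,f)$ is concave on the convex set $\{\delta\geq d_1\}$, and
\[
F_1\cdot(x_2-x_1)\geq H(f_1)+\Lambda\mu^2,\qquad F_2\cdot(x_1-x_2)\geq-H(f_2).
\]
Adding, we get $(F_1-F_2)\cdot(x_2-x_1)\geq\Lambda\mu^2-C\mu(\mu+\eps_1+\eps_2)$. It remains to fix $\Lambda$ large and use \eqref{diff}.
\end{proof}

\section{Uniqueness and nondegeneracy of positive solutions in large domains}\label{sec:large}

Throughout this section, $a:=\frac N{p+1}-\frac{N-2s}2\in(0,s)$.

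\subsection{A virial inequality}

Fix a unit vector $e$ and a continuous function $y\geq0$, and put $\rho=y^p$. A \emph{chord} of level $t>0$ is a connected component $I$ of the intersection of $\{\rho>t\}$ with a line parallel to $e$. We write $dI$ for Lebesgue measure in $t$ and in the line, times counting measure on the components. Thus $\la\rho,h\ra=\int(\int_Ih)\,dI$. Keeping only the chords of length greater than $\ell$ defines a function $\rho_{>\ell}\leq\rho$. Since chords are nested, those of length greater than $\ell$ through a point $x$ are the ones with $t<\rho_{>\ell}(x)$.

Let $m_I$ be the $e$-coordinate of the midpoint of a bounded chord $I$. For bounded chords on different lines, set
\[
\mathfrak d(I,J):=-(m_I-m_J)\int_I\int_J\partial_eG(x-z).
\]
Since $G$ is radial and strictly decreasing, $\mathfrak d(I,J)\geq0$, with equality only if $m_I=m_J$. Define
\[
D_{e,\ell}(y):=\frac12\iint_{|I|,|J|\leq\ell}\mathfrak d(I,J)\,dI\,dJ+\frac{p-1}{2(p+1)}\int\rho_{>\ell}^{1+1/p}.
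\]

\begin{lemma}\label{virial}
Let $y_n\geq0$ be compactly supported and uniformly equicontinuous, with $y_n\leq C_1$ and $\int y_n\leq C_1m_n$, where $m_n>0$. Let $\eps\in(0,1)$, and assume that $|y_n-G*y_n^p|\leq\eps$ outside a set of measure $o(m_n)$. Then, for every orthonormal basis $e_1,\dots,e_N$ and all large $n$, there are $\ell_1,\dots,\ell_N\geq1/\eps$ such that
\[
\int(ay_n^{p+1}-sy_n^2)+\sum_{i=1}^ND_{e_i,\ell_i}(y_n)\leq C\eps m_n,\qquad C=C(N,s,p,C_1).
\]
\end{lemma}

\begin{proof}
We drop the index $n$, put $v=G*\rho$, and write $\preceq$ for an inequality that holds up to an additive error $C\eps m$ when $n$ is large. Let $E=\{|y-v|>2\eps\}$. By equicontinuity and a covering argument, the neighborhood of $E$ of any fixed radius has measure $o(m)$.

Fix $e$, and split $\rho=\rho_1+\rho_2+\rho_3$ according to whether the length of a chord lies in $(0,\ell]$, $(\ell,\ell^2]$ or $(\ell^2,\infty)$. Given $\ell_0=\ell_0(\eps)\ge1/\eps$, one of the values $\ell=\ell_0^{2^j}$ with $0\le j\leq1/\eps$ has $\int\rho_2\leq C\eps m$, and we choose it. Let $v_j=G*\rho_j$.

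The measure $\partial_e\rho_3$ has total mass at most $2\ell^{-2}\int\rho$. Therefore the oscillation $\operatorname{osc}(x)$ of $v_3$ on the segment $[x-\ell e,x+\ell e]$ satisfies $\int\operatorname{osc}\leq Cm/\ell$. Let $\Gamma_e(z)=-(z\cdot e)\partial_eG(z)\geq0$. Then $\Gamma_e-G=-\partial_e((z\cdot e)G)$ is an $L^1$ limit of $e$-derivatives of integrable functions, as one sees by cutting off. So, for $\ell_0$ large,
\begin{equation}\label{slow}
\int\operatorname{osc}+\,|\Gamma_e*\rho_3-v_3|_1\preceq0 .
\end{equation}

We estimate separately the three contributions to the identity
\[
\frac1{p+1}\int y^{p+1}=\int\Big(\int_I(y-t^{1/p})\Big)dI .
\]
For a chord with endpoints $b,b'$, let
\[
\Lambda_I(h):=\int_Ih-|I|\,\frac{h(b)+h(b')}2=\int_I(m_I-x\cdot e)\,\partial_eh,
\]
where the second form is used only for smooth $h$. The inner integral in the identity is $\Lambda_I(y)$. Chords of length at most $\ell$ whose closure meets $E$ contribute $o(m)$, so on short chords we may replace $y$ by $v_1+v_2+v_3$. Here $v_2$ contributes at most $\la\rho_1,v_2\ra\preceq0$, and $v_3$ at most $\la\rho_1,\operatorname{osc}\ra\preceq0$. For $v_1$, note that the functions $v_J=\int_JG(\cdot-z)$ satisfy
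\[
\Lambda_I(v_J)+\Lambda_J(v_I)=\int_I\int_J\Gamma_e(x-z)-\mathfrak d(I,J).
\]
Thus $v_1$ contributes $\frac12\la\rho_1,\Gamma_e*\rho_1\ra-D'$, where $D'$ is the first term of $D_{e,\ell}(y)$.

The chords of intermediate length contribute at most $C\int\rho_2$. The long ones contribute
\[
\la\rho_3,y\ra-\frac p{p+1}\int\rho_3^{1+1/p}\preceq\la\rho_1,v_3\ra+\la\rho_3,v_3\ra-\frac p{p+1}\int\rho_3^{1+1/p}.
\]
Adding up, and using \eqref{slow} and $\Gamma_e\geq0$, we obtain
\[
\frac1{p+1}\int y^{p+1}\preceq\frac12\la\rho,\Gamma_e*\rho\ra-D'+\frac12\la\rho_3,v_3\ra-\frac p{p+1}\int\rho_3^{1+1/p}.
\]
If $[x-\ell e,x+\ell e]$ does not meet $E$, then $y\geq v_3(x)-\operatorname{osc}(x)-2\eps$ on this segment. The same lower bound then holds for $\rho_{>\ell}^{1/p}(x)$. It follows that
\[
\la\rho_3,v_3\ra\preceq\int\rho_{>\ell}^{1+1/p}\preceq\int\rho_3^{1+1/p},\qquad\text{and so}\qquad\frac1{p+1}\int y^{p+1}+D_{e,\ell}(y)\preceq\frac12\la\rho,\Gamma_e*\rho\ra .
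\]
Finally we sum over the basis. The Fourier transform shows that $\sum_i\Gamma_{e_i}=(N-2s)G+2s\,G*G$. So the right-hand sides add up to $\frac{N-2s}2\la\rho,v\ra+s\int v^2\preceq\int(\frac{N-2s}2y^{p+1}+sy^2)$.
\end{proof}

\subsection{Convergence to a single peak}

Let $\Omega=\Omega_n$ be bounded convex domains with $r(\Omega_n)\to\infty$. Let $u=u_n$ be arbitrary solutions of \eqref{P}, and let $\bar u=\bar u_n$ be least-energy solutions. Limits refer to $n\to\infty$, and we pass to subsequences freely.

\begin{lemma}\label{least}
There are points $\bar x\in\Omega$ with $\delta(\bar x)\to\infty$ such that $\bar f:=k(\bar u)(\bar x+\cdot)\to k(Q)$ in $C^1$. For large $n$, $\bar f\in\cF$ is centered and $\sup_{|z|\geq L-1}\bar u(\bar x+z)<t_0$.
\end{lemma}

\begin{proof}
As $\Omega$ contains large balls, $\bar u$ is a minimizing sequence for $\|w\|/|w|_{p+1}$ in $H^s(\R^N)$. By concentration-compactness, $\bar u\to Q$ in $H^s$ after translations. Then $\delta(0)\to\infty$, since otherwise $Q$ would vanish on a half-space. The usual bootstrap applied to $\bar u\leq G*\bar u^p$ gives a uniform bound. Hence $G*\bar u^p\to Q$ uniformly, so $\bar u\leq Q+o(1)$ in $\R^N$. Also $\bar u\to Q$ in $C^1_{\rm loc}$. Take as $\bar x$ the barycenter of $k(\bar u)$.
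\end{proof}

We now separate the isolated peaks of $u$ from the rest. The small constant $\eta_1$ and the large constant $R_0\geq d_1+4L$ will depend only on $N,s,p$. Let $S:=\{u>t_0\}$.

\begin{definition}
For $R\geq R_0$, a point $x$ is an \emph{$R$-peak} if
\begin{itemize}
\item $\delta(x)\geq2R$ and $S\cap B_R(x)\subset B_L(x)$;
\item $f_x:=k(u)(x+\cdot)\one_{B_L}$ belongs to $\cF$ and is centered;
\item $h_x:=u(x+\cdot)-w_{\Omega-x,f_x}$ satisfies $[h_x]\leq\eta_1$.
\end{itemize}
We denote by $\mathcal P_R$ the set of $R$-peaks, and put
\[
S_R:=S\setminus\bigcup_{x\in\mathcal P_R}B_L(x),\qquad m_R:=\int_{S_R}u^{p+1},\qquad f^R:=k(u)\one_{S_R},\qquad w^R:=w_{\Omega,f^R}.
\]
\end{definition}

Two $R$-peaks at distance less than $R-L$ are barycenters of the same function, so they coincide. Thus $R$-peaks are $R/2$-separated, they are at distance at least $R$ from $S_R$, and $f^R\in C_c^1(\Omega)$. By Lemma~\ref{basic}(i),
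\begin{equation}\label{close}
0\leq u-w^R\leq C\sum_{x\in\mathcal P_R}W(\cdot-x),\qquad\text{so}\quad u-w^R\leq CR^{-\alpha}\ \text{ within distance $R/2$ of }S_R .
\end{equation}
We take $R_0$ so large that $w^R\geq u/2$ on $S_R$, and $\widetilde G*f\leq t_0/2$ outside $B_{R_0-1}$ for all $f\in\cF$.

Lemma~\ref{choice}(a) applies to $h_x$. So $\eps(x,f_x)\leq C[h_x]$, and $w^R(x+\cdot)\leq h_x\leq C\eta_1$ in $B_L$. For $\eta_1$ small we therefore have
\begin{equation}\label{below}
w^R\leq t_0\quad\text{outside }S_R .
\end{equation}

Let $\Phi(t):=N\hat k(t)-\frac{N-2s}2\,tk(t)$, so that $\Phi(t)-\Psi(t)=at^{p+1}-st^2$. For $0\le f\in C^1_c(\Omega)$, write $\bar P(f):=P(\Omega-\bar x,f(\bar x+\cdot))$.

\begin{lemma}\label{poho}
If $\eta_1$ is small and $n$ is large, then for all $R\geq R_0$
\[
0\le\frac{c_0}2\sum_{x\in\mathcal P_R}[h_x]+\bar P(f^R)\leq\int_{S_R}\Phi(u)-\int\Psi(w^R)\leq Cm_R .
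\]
\end{lemma}

\begin{proof}
Write $k(u)=f^R+\sum_xf_x(\cdot-x)$. Since $u\nabla k(u)=\nabla(uk(u)-\hat k(u))$, integration by parts gives $\la\nabla f_x,u(x+\cdot)\ra=0$ and
\[
\bar P(k(u))=\sum_x\la Zf_x,u(x+\cdot)\ra+\int_{S_R}\Phi(u)-\int\Psi(u).
\]
By Lemma~\ref{basic}(i), the superadditivity of $\Psi$ and Lemma~\ref{choice}(a), it follows that
\[
\bar P(k(u))\leq\sum_x\big(P(\Omega-x,f_x)-c_0[h_x]\big)+\int_{S_R}\Phi(u)-\int\Psi(w^R).
\]
On the other hand, by Lemma~\ref{basic}(iv),
\begin{align*}
\bar P(k(u))&\geq\bar P(f^R)+\sum_x\bar P(f_x(\cdot-x))\\
&=\bar P(f^R)+\sum_x\big(P(\Omega-x,f_x)+(\bar x-x)\cdot F(x,f_x)\big).
\end{align*}
Proposition~\ref{mono}, applied to $(x,f_x)$ and $(\bar x,\bar f)$, gives $(\bar x-x)\cdot F(x,f_x)\geq-C[h_x]^2\geq-\frac{c_0}2[h_x]$. The last inequality of the lemma holds because $\Phi(t)\le Ct^{p+1}$ and $\Psi\ge0$.
\end{proof}

We have no uniform bound for $u$ near $\partial\Omega$. The next lemma shows that this region is negligible.

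\begin{lemma}\label{layer}
For fixed $d>0$ and $R\geq R_0$, we have $\int_{S_R\cap\{\delta<d\}}u^{p+1}=o(m_R)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $d$. Let $w=w^R$, $0<t<d$ and $\psi=t^{-s}w$. By Lemma~\ref{universal}, $0\leq Aw\leq C\delta^{-2s}w$ in $\{0<\delta<2d\}$. Hence, if $\delta(x)=t$, Harnack's inequality and Hopf's lemma give
\[
w(z)\geq c\,\psi(x)(t-|z-x|)^s\qquad\text{for }z\in B_t(x).
\]
Let $0<\tau<t/2$, and let $\{x_j\}$ be a maximal $\tau$-separated subset of $\{\delta=t\}$. Choose unit vectors $\nu_j$ with $x_j+t\nu_j\in\partial\Omega$, and let $z_j=x_j+(t+\tau/2)\nu_j$. The projection of $z_j$ onto the convex set $\{\delta\geq t\}$ is $x_j$, so the balls $B_{\tau/2}(z_j)$ are disjoint. They lie in $(\Omega+B_\tau)\setminus\overline\Omega$, and on the $j$-th ball $-(-\Delta)^sw\geq c\,\psi(x_j)\tau^{-s}$.

Put $\varphi=\sigma\tau^s\sum_j\psi(x_j)\zeta(2(\cdot-z_j)/\tau)$. The cross terms in $\|\varphi\|^2$ are nonpositive. So, for a small fixed $\sigma>0$,
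\begin{align*}
T(\Omega+B_\tau,f^R)-T(\Omega,f^R)&\geq J_{f^R}(w+\varphi)-J_{f^R}(w)\geq-\cE(w,\varphi)-\tfrac12\|\varphi\|^2\\
&\geq(c\sigma-C\sigma^2)\tau^N\sum_j\psi(x_j)^2\geq c\tau\int_{\{\delta=t\}}\psi^2 .
\end{align*}
The last step uses Harnack's inequality, and the fact that a convex surface has area at most $C\tau^{N-1}$ in a ball of radius $\tau$.

By convexity, $\Omega+B_\tau\subset\bar x+(1+\tau/\delta(\bar x))(\Omega-\bar x)$. Letting $\tau\to0$, we get $\bar P(f^R)\geq c\,\delta(\bar x)\int_{\{\delta=t\}}\psi^2$ from Lemma~\ref{basic}(iii). Integrating in $t$ and using Lemmas~\ref{universal} and~\ref{poho}, we conclude that
\[
\int_{S_R\cap\{\delta<d\}}u^{p+1}\leq C\int_{\{0<\delta<d\}}\frac{w^2}{\delta^{2s}}\leq\frac{C\bar P(f^R)}{\delta(\bar x)}\leq\frac{Cm_R}{\delta(\bar x)} .\qedhere
\]
\end{proof}

\begin{proposition}\label{single}
For large $n$ there is an $R_0$-peak $x$ such that $k(u)(x+\cdot)=f_x$.
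\end{proposition}

\begin{proof}
Write $S_0=S_{R_0}$ and $m_0=m_{R_0}$. Suppose first that $m_0=0$. Since $\max u\geq1$, there is an $R_0$-peak $x$. Lemma~\ref{poho} and \eqref{tail} give $h_x\equiv0$, and the claim follows. We now assume that $m_0>0$ along a subsequence, and derive a contradiction.

\emph{Step 1. For every large integer $j$, and for $n$ large, there is $R\in\{2^j,2^{j+1},\dots,2^{2j}\}$ such that $R^{-\alpha}m_R\leq Cm_0/j$.}

Fix $R\geq R_0$ and let $x\in\mathcal P_{R_0}\setminus\mathcal P_R$. By Lemma~\ref{layer}, the points $x$ with $\delta(x)<2R$ together contribute $o(m_R)$ to $m_R$. For any other $x$ there is $z\in S$ with $R_0\leq|z-x|<R$. By Lemma~\ref{universal} and the choice of $R_0$, we have $h_x\geq t_0/4$ on a ball of fixed radius around $z-x$. So $[h_x]\geq cR^{-\alpha}$ by \eqref{tail}. Hence, for large $n$,
\[
m_R\leq2m_0+C\,\#\{x\in\mathcal P_{R_0}:[h_x]\geq cR^{-\alpha}\}.
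\]
Multiply by $R^{-\alpha}$ and sum over the stated values of $R$. The result is at most $Cm_0+C\sum_{x\in\mathcal P_{R_0}}[h_x]$, which is at most $Cm_0$ by Lemma~\ref{poho}. This proves Step 1.

\emph{Step 2. We apply the virial inequality.}

Fix $j$, and pass to a subsequence along which the radius $R$ of Step 1 is constant. Let
\[
w=w^R,\qquad\tilde\rho=f^R+g(w),\qquad y=\min\{1,(\delta-2)_+\}\,w .
\]
By Lemma~\ref{universal}, \eqref{tail} and interior estimates, the functions $y$ are uniformly bounded and equicontinuous. We have $w\leq\widetilde G*f^R$, so $\int(w+\tilde\rho)\leq Cm_R$. For $d'\geq2d$,
\[
\int_{\{\delta<d\}}(w+\tilde\rho)\leq C\int_{\{\delta<d'\}}f^R+C(d')^{-2s}m_R .
\]
By Lemma~\ref{layer}, the left-hand side is therefore $o(m_R)$ for each fixed $d$. Since $G_{B_d}1(0)\to1$ as $d\to\infty$, this implies
\[
|G*\tilde\rho-w|_1=\la\tilde\rho,1-G_\Omega1\ra=o(m_R).
\]
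By \eqref{below}, $\tilde\rho=w^p+(k(u)-k(w))\one_{S_R}$. By \eqref{close}, the last term is at most $CR^{-\alpha}$ where $\delta\geq3$. Chebyshev's inequality now shows that Lemma~\ref{virial} applies with $m_n=m_R$ and $\eps=CR^{-\alpha}$. Moreover, by Lemmas~\ref{poho} and~\ref{layer}, \eqref{close} and \eqref{below},
\[
0\leq\int_{S_R}\Phi(u)-\int\Psi(w)\leq\int(ay^{p+1}-sy^2)+CR^{-\alpha}m_R+o(m_R).
\]
Thus, for every vector $e$ of a given orthonormal basis and for large $n$, we have $D_{e,\ell}(y)\leq Cm_0/j$ with some $\ell\geq cR^\alpha$.

Fix a countable dense family of orthonormal bases, and let $\mathcal V$ be the set of their vectors. Letting $j\to\infty$ along a diagonal sequence, we obtain radii $R=R_n\to\infty$ and lengths $\ell=\ell_{n,e}\to\infty$ such that
\begin{equation}\label{Dsmall}
D_{e,\ell}(y)=o(m_0)\qquad\text{for every }e\in\mathcal V.
\end{equation}

\emph{Step 3. For all $r,\theta>0$, the set of $z\in S_0$ with $\sup_{B_r(z)}|u-1|>\theta$ has measure $o(m_0)$.}

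Suppose that this set has measure at least a fixed positive multiple of $m_0$. Regard $D_{e,\ell}(y)$ as the total mass of a measure on $\R^N$, by placing $\mathfrak d(I,J)$ at the left endpoint of $I$. Let $\tilde u=u\one_{S\cap\{\delta<2\}}$. By Lemma~\ref{layer}, $|W*\tilde u|_1=o(m_0)$. By the same lemma, \eqref{Dsmall} and Chebyshev's inequality, our set contains points $z_n$ such that
\begin{itemize}
\item $\delta(z_n)\to\infty$ and $(W*\tilde u)(z_n)\to0$;
\item for each $e\in\mathcal V$, the mass of $D_{e,\ell}(y)$ in any ball of fixed radius around $z_n$ tends to $0$.
\end{itemize}
Since $u-\tilde u\leq C$, a subsequence of $u(z_n+\cdot)$ converges in $C^1_{\rm loc}$ to a bounded solution of $AU=U^p$ in $\R^N$. We have $U(0)\geq t_0$ and $U\not\equiv1$, so $U$ is positive and not constant. Since $z_n\in S_{R_n}$, \eqref{close} shows that $y(z_n+\cdot)\to U$ locally uniformly as well.

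Let $e\in\mathcal V$ with $\partial_eU\not\equiv0$; such directions are dense. By Lemma~\ref{stable}, $\partial_eU$ takes both signs. So the chords $I$ of $U^p$ with a finite left endpoint, and the chords $J$ with a finite right endpoint, both form sets of positive measure. By Sard's theorem, almost every level is regular on a given line. Hence, for almost every such pair, $I$ and $J$ are limits of chords $I_n$ and $J_n$ of $y^p(z_n+\cdot)$ with the same levels and lines, and the endpoints converge in $[-\infty,\infty]$. By the choice of $z_n$, along a subsequence and for almost every pair, we have $|I_n|,|J_n|\leq\ell$ eventually and $\mathfrak d(I_n,J_n)\to0$.

If $I$ or $J$ were unbounded, then $m_{I_n}-m_{J_n}\to+\infty$, while $-\int_{I_n}\int_{J_n}\partial_eG$ would have a positive limit. Indeed, this limit is $\int_JG(b-z)$ if $I$ is a half-line with endpoint $b$, and symmetrically if $J$ is a half-line. Therefore $I$ and $J$ are bounded, and $m_I=m_J$. So almost all chords that are not full lines are bounded and have their midpoints on one hyperplane $H_e\perp e$.

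It follows that $U$ is symmetric with respect to $H_e$ and nonincreasing away from it. By the strong maximum principle for antisymmetric functions, $\partial_eU\neq0$ outside $H_e$. The common point $x_*$ of $N$ such hyperplanes with independent normals is a critical point of $U$, so it lies on every $H_e$. Thus $U$ is radial and decreasing about $x_*$.

The limit of $U$ at infinity is $0$ or $1$. In the second case $U-1>0$ would satisfy $(-\Delta)^s(U-1)\geq(p-1)(U-1)$. This is impossible, since the first Dirichlet eigenvalue of a large ball is less than $p-1$. So $U=Q(\cdot-x_*)$ by Proposition~\ref{entire}. But then, for large $n$, the barycenter $x$ of $k(u)\one_{B_L(z_n+x_*)}$ is an $R_0$-peak with $z_n\in B_L(x)$. This contradicts $z_n\in S_0$.

\emph{Step 4. Conclusion.}

If $|u-1|\leq\theta$ on $B_r(z)$ with $\theta$ small, then no $R_0$-peak lies within distance $r-R_0$ of $z$. For large $r$, \eqref{close} then gives $|w^{R_0}(z)-1|\leq\theta+Cr^{-2s}$. So Step 3 and Lemmas~\ref{universal}, \ref{poho} and~\ref{layer} yield
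\[
0\leq\int_{S_0}\big(\Phi(u)-\Psi(w^{R_0})\big)=\big(\Phi(1)-\Psi(1)+o(1)\big)m_0=(a-s+o(1))m_0 .
\]
This is a contradiction, because $a<s$.
\end{proof}

\subsection{Uniqueness and nondegeneracy}

\begin{proof}[Proof of Theorem~\ref{main}]
It is enough to show, for any sequences $\Omega$, $u$, $\bar u$ as above, that $u=\bar u$ and $\bar u$ is nondegenerate when $n$ is large.

\emph{Uniqueness:} Let $x$ be given by Proposition~\ref{single}. The pairs $(x,f_x)$ and $(\bar x,\bar f)$ have zero force and zero defect. Proposition~\ref{mono} gives $u(x+\cdot)=\bar u(\bar x+\cdot)$. Comparing positivity sets, we find $\Omega-x=\Omega-\bar x$. As $\Omega$ is bounded, $x=\bar x$ and $u=\bar u$.

\emph{Nondegeneracy:} Fix a large $n$, let $v$ solve \eqref{L}, and put $u_t=u+tv$. The barycenter of $k(u_t)$ has the form $x_t=\bar x+t\xi+o(t)$ as $t\to0$. By Lemma~\ref{least}, $f_t=k(u_t)(x_t+\cdot)$ is a centered element of $\cF$ for small $t$. Since $Au_t=k(u_t)+g(u_t)+o(t)$ uniformly in $\Omega$, we have $|w_{\Omega,k(u_t)}-u_t|_\infty=o(t)$. Together with $\la\nabla k(u_t),u_t\ra=0$, this shows that the force and the defect of $(x_t,f_t)$ are $o(t)$. Proposition~\ref{mono} now gives
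\[
\la W,|u_t(x_t+\cdot)-u(\bar x+\cdot)|\ra=o(t).
\]
Hence $v=-\xi\cdot\nabla u$ in $\Omega$.

Suppose that $\xi\neq0$. Slide a closed ball contained in $\Omega$ in the direction $\xi$, until it touches $\partial\Omega$ at a point $z$. By convexity, its outer normal $\nu$ at $z$ satisfies $\nu\cdot\xi>0$. Hopf's lemma then gives $\liminf_{\tau\downarrow0}\tau^{-s}u(z-\tau\xi)>0$. This is impossible, because $u(z)=0$ and $\xi\cdot\nabla u=-v$ is bounded. So $\xi=0$ and $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sym}]
Let $u_n$ solve \eqref{P} in domains $\Omega_n$ as in the statement, with $r(\Omega_n)\to\infty$. Symmetry and convexity in the coordinate directions imply $B_{r(\Omega_n)}\subset\Omega_n$. By \cite{JW}, $u_n$ is even in each $x_i$ and strictly decreasing in $|x_i|$ in $\Omega_n$. Lemma~\ref{universal} gives $1\leq|u_n|_\infty=u_n(0)\leq C$. So a subsequence converges locally to a positive solution $U$ in $\R^N$, which is even in each $x_i$ and nonincreasing in $|x_i|$.

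Let $U_i=\lim_{t\to\infty}U(\cdot+te_i)$ and $\varphi\in C_c^\infty(\R^N)$. Apply Lemma~\ref{odd} to the odd extension of $\varphi(\cdot-te_i)$, and let $n\to\infty$ and then $t\to\infty$. This gives $\mathcal B_{U_i}(\varphi)\geq0$, so $U_i=0$ by Lemma~\ref{stable}. By monotonicity, $U$ tends to $0$ at infinity. Proposition~\ref{entire} gives $U=Q$, and by monotonicity again $u_n\to Q$ uniformly in $\R^N$.

Next, every solution of \eqref{L} is even in each variable. Otherwise its odd part with respect to $x_1$, say, is nonzero, and Lemma~\ref{odd} shows that $\partial_1u_n$ is bounded. But the largest ellipsoid $\{x_1^2/t^2+|x'|^2<1\}$ contained in $\Omega_n$ touches $\partial\Omega_n$ at a point with $x_1\neq0$. By Hopf's lemma, $\partial_1u_n$ is unbounded near that point.

We finish as in \cite{DIS}. If uniqueness or nondegeneracy fails along the sequence, let $v_n$ be the difference of two solutions or a solution of \eqref{L}, normalized by $|v_n|_\infty=1$. It is even in each variable, and $v_n=G_{\Omega_n}(c_nv_n)$ with $c_n\to pQ^{p-1}$ uniformly. By \eqref{comp}, $|v_n|\leq CW$. So a subsequence converges uniformly to a nonzero element of the kernel of $A-pQ^{p-1}$ which is even in each variable. This contradicts Proposition~\ref{FLS}(ii).
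\end{proof}

\end{document}
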